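\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\vec H}
\newcommand{\muu}{\vec\mu_s}
\newcommand{\nuu}{\vec\nu}
\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{\,{:}#1{:}\,}
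\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Law}{Law}

\begin{document}

\title[The steady state of the stochastic cubic wave equation]
{The steady state of the stochastic cubic wave equation in two and three dimensions is equivalent to a Gaussian measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the damped defocusing cubic wave equation on $\T^2$ and $\T^3$, driven by a Gaussian noise with a power-law spectrum. We prove that its unique invariant measure is equivalent to the Gaussian measure of the linear equation, with finite relative entropy. The result covers arbitrarily weak damping and every regularity at which solutions are functions. In two dimensions it answers a question of Forlano and Tolomeo. It also implies that the Gaussian measure is quasi-invariant uniformly in time. The two main ingredients are (i) an optimal transport inequality, which bounds the entropy of a steady state by its entropy production, and (ii) a renormalized energy estimate in expectation, which uses dispersion.
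\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}

This paper concerns the long-time statistics of the damped and randomly forced cubic wave equation on $\T^d=(\R/2\pi\Z)^d$, $d=2,3$:
\begin{equation}\label{SNLW0}
\dt^2u+\g\dt u-\Delta u+mu+u^3=\sqrt{2\g}\,\jb{\nabla}^{-s}\xi .
\end{equation}
Here $u$ is real-valued, $\xi$ is a space-time white noise, $m\in\R$, and $0<\g\le1$. Put $A=1-\Delta$ and $f(u)=u^3+(m-1)u$. The pair $\vec u=(u,v)$ then solves
\begin{equation}\label{SNLW}
\begin{cases}
\dt u=v,\\
\dt v=-Au-\g v-f(u)+\sqrt{2\g}\,A^{-s/2}\xi .
\end{cases}
\end{equation}

Let $\HH^\beta=H^\beta\times H^{\beta-1}$. When $f$ is removed, \eqref{SNLW} preserves the Gaussian measure $\muu$ with Cameron--Martin space $\HH^{s+1}$. This is the law of
\[
\Big(\sum_{k\in\Z^d}\frac{g_k}{\jb k^{s+1}}e^{ik\cdot x},\ \sum_{k\in\Z^d}\frac{h_k}{\jb k^{s}}e^{ik\cdot x}\Big),
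\]
where $g_k,h_k$ are standard complex Gaussians, independent apart from the constraint that both series are real. The first series has every H\"older--Besov regularity below
\[
\s=s+1-\tfrac d2 ,
\]
and it is a function exactly when $\s>0$. We assume $\s>0$ throughout.

Let $S(t)$ be the flow of \eqref{SNLW} without $f$ and $\xi$, and let $\C^\alpha=B^\alpha_{\infty,\infty}$. Following \cite{FT2}, we define $\X^\alpha$ as the completion of pairs of trigonometric polynomials under the norm
\[
\|\vec u\|_{\X^\alpha}=\sup_{t\ge0}e^{\g t/8}\|S(t)\vec u\|_{\C^\alpha\times\C^{\alpha-1}} .
\]
We fix any $\alpha_0\in(0,\s)$ and take $\X=\X^{\alpha_0}$ as phase space. It carries $\muu$, and \eqref{SNLW} is globally well-posed on it (Subsection \ref{SUB:WP}). We write $\Ent(\rho)=\int\log\frac{d\rho}{d\muu}\,d\rho$ for the entropy of a probability measure $\rho$ relative to $\muu$.

\begin{theorem}\label{THM}
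Let $d=2$ and $s>0$, or $d=3$ and $s>\frac12$. Let $m\in\R$ and $0<\g\le1$. Then \eqref{SNLW} has exactly one invariant probability measure $\nuu$ on $\X$. The measures $\nuu$ and $\muu$ are mutually absolutely continuous, and $\Ent(\nuu)<\infty$.
\end{theorem}

The noise and the damping do not satisfy the fluctuation--dissipation relation for the energy, so $\nuu$ is not a Gibbs measure and no formula for it is available. The theorem says that it nevertheless has the same null sets as $\muu$. Every almost sure statement about the small scales of the Gaussian field, such as its exact modulus of continuity, therefore holds in the nonlinear steady state.

\begin{corollary}\label{COR}
Under the same assumptions, let $\muu^{\,t}$ be the law at time $t$ of the solution with initial law $\muu$. For every $\eps>0$ there is $\delta>0$ such that, for all $t\ge0$ and all Borel sets $B\subset\X$,
\[
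\muu(B)<\delta\ \Longrightarrow\ \muu^{\,t}(B)<\eps
\qquad\text{and}\qquad
\muu^{\,t}(B)<\delta\ \Longrightarrow\ \muu(B)<\eps .
\]
Moreover, $\frac1T\int_0^T\muu^{\,t}dt\to\nuu$ in total variation as $T\to\infty$.
\end{corollary}

The study of quasi-invariant Gaussian measures for Hamiltonian PDEs was started by Tzvetkov \cite{Tz}. For the deterministic equation ($\g=0$), quasi-invariance of $\muu$ was proved by Oh and Tzvetkov \cite{OTz} on $\T^2$, and by Gunaratnam, Oh, Tzvetkov, and Weber \cite{GOTW} on $\T^3$ for even $s\ge4$. Sosoe, Trenberth, and Xian \cite{STX} extended the latter result to $s>\frac52$. The bounds in these works deteriorate with time.

The closest result to ours is due to Forlano and Tolomeo \cite{FT2}. For \eqref{SNLW0} with $d=2$, $m=\g=1$, and $s>0$, they proved that $\muu^{\,t}\ll\muu$ at each finite time. They asked whether the invariant measure, which they had shown to be unique in \cite{FT1}, is also absolutely continuous. They pointed out that this does not follow from quasi-invariance, because the equation is not strong Feller. Theorem \ref{THM} answers their question, gives the reverse absolute continuity, and does both in three dimensions as well. For $d=3$ we know of no earlier absolute continuity result for \eqref{SNLW0}, even at finite times.

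Our proof works directly with the entropy of the steady state. The noise acts only on $v$, so the entropy production controls only the conditional law of $v$ given $u$. The first ingredient recovers the law of $u$ from this information, at the price of the weak norm $\|f(u)\|_{H^{s-1}}$. The second ingredient bounds the entropy production. It starts from the simultaneous renormalization of \cite{OTz,GOTW}. Since only an expectation has to be estimated, we can then iterate the equation and use the decay of the wave kernel. This is what reaches $s>\frac12$ on $\T^3$.

\subsection{Remarks and comments}

(i) A drift with values in $H^s$ could be removed by Girsanov's theorem. The drift $f(u)$ only has regularity below $s+1-\frac d2\le s$. For parabolic equations the missing regularity can come from the semigroup, as in the work of Mattingly and Suidan \cite{MS}. For the two-dimensional Navier--Stokes equations, equivalence of the steady state and the Gaussian measure was proved by Coe, Hairer, and Tolomeo \cite{CHT}. The semigroup $S(t)$ has no such smoothing.

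\smallskip
(ii) For $d=3$ and $\frac12<s\le\frac32$, typical solutions have infinite energy. For the deterministic equation, the transport of $\muu$ at such low regularity was posed as a problem in \cite[Subsection 1.2]{GOTW}. When $\s\le0$, the cube has to be renormalized, and we prove nothing in that range. Singularity results for parabolic equations requiring renormalization can be found in \cite{HKN}.

\smallskip
(iii) The condition $f(u)\in H^{s-1}$ holds for samples of $\muu$ because $d\le3$. Dimension four is also where Gaussian measures become singular under nonlinear Schr\"odinger flows \cite{Coe}.

\smallskip
(iv) Bounding the Fisher information of an invariant measure by the drift goes back to Bogachev and R\"ockner \cite{BR}. The test function in Lemma \ref{LEM:hypo}, and the way its Hessian term is compared with a conditional entropy, are taken from Lu's work \cite{Lu} on Langevin dynamics with convex potentials. They rest on the transport argument of Cordero-Erausquin \cite{CE}. What we add there is that, in a steady state, an arbitrary force costs only a norm which is one derivative weaker than the Girsanov norm. Uniqueness is proved by asymptotic coupling, as in \cite{HMS,FT1}; see also \cite{LL} for $d=3$ with degenerate noise.

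\smallskip
(v) Our bounds are not uniform as $\g\to0$, and the theorem makes no claim about $\g=0$. This leaves the following question.

\smallskip
\noindent{\bf Problem.} {\it Determine the behavior of $\Ent(\nuu)$ as $\g\to0$.}

\subsection{Organization}
Section \ref{SEC:tool} collects linear and Gaussian estimates and proves a growth bound which is uniform in time. Section \ref{SEC:proof} deduces Theorem \ref{THM} and Corollary \ref{COR} from two propositions. The entropy inequalities (Proposition \ref{PROP:ent}) are proved in Section \ref{SEC:ent}, and the energy estimate (Proposition \ref{PROP:energy}) in Section \ref{SEC:energy}.

\section{Analytic and stochastic toolbox}\label{SEC:tool}

The torus carries its normalized Lebesgue measure. Frequency parameters are dyadic and at least $1$. The operator $P_{\le L}$ has symbol $\chi(k/L)$, where $0\le\chi\le1$ is smooth and radial, equals $1$ on the unit ball, and vanishes outside the ball of radius $2$. We set $P_1=P_{\le1}$, $P_L=P_{\le L}-P_{\le L/2}$, and $P_{>L}=1-P_{\le L}$. We write $I_j=[j,j+1]$ and $L^p_j=L^p(I_j\times\T^d)$. Constants may depend on $d,s,m,\g$, but not on the truncation parameter $n$ introduced below.

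\subsection{Linear estimates}

Let $\omega=(A-\g^2/4)^{1/2}$ and $\D(t)=e^{-\g t/2}\omega^{-1}\sin(t\omega)$, so that $S(t)(0,F)=(\D(t)F,\dt\D(t)F)$.

\begin{lemma}\label{LEM:lin}
\textup{(i)} Let $d=3$, and let $b$ vary in a bounded set of smooth functions supported in $\{\frac14\le|\xi|\le4\}$. The kernel $K$ with Fourier coefficients $e^{\pm it\omega(k)}b(k/L)$ satisfies
\[
\|K\|_{L^1}\les\jb t^CL,\qquad \|K\|_{L^\infty}\les\jb t^CL^3\jb{Lt}^{-1}.
\]
\textup{(ii)} For $t\ge0$, $\ell\in\{0,1\}$, and $2\le p\le\infty$, we have $\|P_L\dt^\ell\D(t)\|_{L^p\to L^p}\les e^{-\g t/3}L^{\ell-2/p}$.

\noindent\textup{(iii)} For $2\le q\le r<4q<\infty$ there is $\delta>0$, equal to $2/q$ if $r=q$, such that for $i\le j$,
\[
\Big\|P_L\int_{I_i\cap(-\infty,t)}\D(t-t')F(t')\,dt'\Big\|_{L^r_j}\les e^{-\g(j-i)/3}L^{-\delta}\|F\|_{L^q_i}.
\]
\end{lemma}

\begin{proof}
The factor $e^{\pm it(\omega(\xi)-|\xi|)}$ can be absorbed in $b$ at the cost of a power of $\jb t$. On $\R^3$, the usual stationary phase estimate for the wave kernel then gives the bound $\jb t^CL^3\jb{Lt}^{-1}\jb{L(|x|-|t|)}^{-10}$. Poisson summation yields (i).

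For $p=2$, (ii) is Plancherel's identity. For $p=\infty$ it follows from (i) if $d=3$, and from $\|K\|_{L^1}\le\|K\|_{L^2}\les L$ if $d=2$. Interpolation gives the other cases, and hence (iii) for $r=q$.

The Strichartz estimate $\|e^{it\omega}g\|_{L^8_0}\les\|g\|_{H^1}$ (see \cite{Sogge}; for $d=2$ it is Sobolev's inequality) gives (iii) with $(q,r,\delta)=(2,8,0)$. By (ii), it also holds with $(\infty,\infty,0)$. Interpolation gives $(q,4q,0)$, and interpolating with the case $r=q$ completes the proof.
\end{proof}

In particular, $\|(0,F)\|_{\X^\alpha}\les\|F\|_{\C^\alpha}$. We also note that $\HH^{s+1}\subset\X$, and that $\X^\beta\subset\X^\alpha$ compactly for $\beta>\alpha$.

\subsection{Gaussian estimates}

Extend $\xi$ to all times, and let
\[
\vec z(t)=(z,\dt z)(t)=\sqrt{2\g}\int_{-\infty}^tS(t-t')(0,A^{-s/2}\xi(t'))\,dt'.
\]
This Gaussian process is stationary in space and time, and $\Law\vec z(t)=\muu$. The two components of $P_LS(\tau)\vec z(t)(x)$ have standard deviations $O(e^{-\g\tau/2}L^{-\s})$ and $O(e^{-\g\tau/2}L^{1-\s})$. They are $\frac12$-H\"older in $(\tau,t,x)$ in mean square, with constant $O(e^{-\g\tau/2}L^C)$. By Kolmogorov's criterion, $\vec z$ is continuous in $\X^\alpha$ for $\alpha<\s$, and
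\begin{equation}\label{zbound}
\E\sup_{t\in I_0}\|\vec z(t)\|_{\X^\alpha}^p<\infty\qquad(p<\infty).
\end{equation}

Colons denote Wick ordering with respect to the covariance of $\vec z$. This is a linear operation on polynomials, and the resulting polynomial may be evaluated at non-Gaussian arguments. If $z_j$ are the Gaussian variables in question and $y_j$ are arbitrary, then
\begin{equation}\label{binom}
\wick{\textstyle\prod_j(z_j+y_j)}=\sum_J\wick{z_J}\prod_{j\notin J}y_j,\qquad z_J=\prod_{j\in J}z_j .
\end{equation}
A Wick product is, up to normalization, a symmetrized tensor product \cite{Janson}. Thus, if $X_l$ are orthogonal elements of a fixed homogeneous chaos and $Y_l$ belong to another one, their Wick products satisfy
\begin{equation}\label{orth}
\E\Big|\sum_l\wick{X_lY_l}\Big|^2\les\sum_l\E|X_l|^2\,\E|Y_l|^2 .
\end{equation}

\begin{lemma}\label{LEM:wick}
Let $z_1,\dots,z_r$ be centered, jointly Gaussian, spatially stationary fields on $\T^d$. Suppose that $\E|\ft z_i(k)|^2\les N_i^{-d}\mathbf 1_{|k|\le2N_i}$. If $\beta$ is deterministic and $|\beta|\le1$, then for all $k\in\Z^d$ and $p<\infty$,
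\[
\Big\|\sum_{k_1+\dots+k_r=k}\beta(k_1,\dots,k_r)\wick{\ft z_1(k_1)\cdots\ft z_r(k_r)}\Big\|_{L^p(\Omega)}\les(\max_iN_i)^{-d/2}.
\]
\end{lemma}

\begin{proof}
Different Fourier coefficients of a stationary field are orthogonal. By repeated use of \eqref{orth}, the second moment is at most a constant times $\sum\prod_i\E|\ft z_i(k_i)|^2$. The frequency belonging to the largest $N_i$ is determined by the others, which gives the case $p=2$. Hypercontractivity gives the rest.
\end{proof}

\subsection{Relative entropy}

Write $\muu=\mu^{(1)}\otimes\mu^{(2)}$. For a probability measure $\rho$ with $u$-marginal $\rho^{(1)}$, let $\Ent_v(\rho)$ be the entropy of $\rho$ relative to $\rho^{(1)}\otimes\mu^{(2)}$. Both $\Ent$ and $\Ent_v$ are convex and weakly lower semicontinuous, and
\begin{equation}\label{chain}
\Ent(\rho)=\Ent(\rho^{(1)}|\mu^{(1)})+\Ent_v(\rho).
\end{equation}
We use three more standard facts.
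\begin{itemize}
\item[(E1)] For probability measures $\rho$ and $\rho'$, we have $\int\varphi\,d\rho\le\Ent(\rho|\rho')+\log\int e^\varphi d\rho'$.
\item[(E2)] (Talagrand \cite{Tal}) There is a coupling of $\vec u\sim\rho$ and $\vec z\,'\sim\muu$ with $\E\|\vec u-\vec z\,'\|_{\HH^{s+1}}^2\le2\Ent(\rho)$.
\item[(E3)] If $\rho_j\to\rho$ weakly and $\sup_j\Ent(\rho_j)<\infty$, then $\rho_j(B)\to\rho(B)$ for every Borel set $B$. Indeed, the densities are uniformly integrable.
\end{itemize}

\subsection{Truncated dynamics: well-posedness and growth bounds}\label{SUB:WP}

Let $\Pi=P_{\le n}$, with $\Pi=1$ for $n=\infty$, and consider
\begin{equation}\label{trunc}
\dt^2u+\g\dt u+Au+\Pi f(\Pi u)=\sqrt{2\g}\,A^{-s/2}\xi .
\end{equation}
Write $u=\zeta+y$, where $\zeta$ solves the linear equation with the same noise and data. Then, with $t_0=0$,
\begin{equation}\label{duh}
\vec y(t)=-\int_{t_0}^tS(t-t')\big(0,\Pi f(\Pi\zeta+\Pi y)(t')\big)\,dt'.
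\end{equation}
The map $\vec u\mapsto(0,\Pi f(\Pi u))$ is locally Lipschitz on $\X$, uniformly in $n$. So there is a unique local solution. Since $\|f(u)\|_{\C^\alpha}\les(1+\|u\|_{L^\infty}^2)\|u\|_{\C^\alpha}$, it continues as long as $\|u\|_{L^\infty}$ stays bounded.

\begin{lemma}\label{LEM:growth}
Let $0<\beta<\alpha$ and $t_0\in\{0,-\infty\}$. Let $y$ solve \eqref{duh} for some function $\zeta$, and set
\[
K_j=1+\|\zeta\|_{L^\infty(I_j;\C^\alpha)}+\|\dt\zeta\|_{L^1(I_j;\C^{\alpha-1})},\qquad
\K_j=\sup_{t_0\le i\le j}\jb{j-i}^{-1}K_i .
\]
If $t_0=-\infty$, assume that $\|\vec y(t)\|_{\HH^1}$ grows at most polynomially as $t\to-\infty$. Then, for $t\in I_j$ in the interval of existence,
\[
\|\vec y(t)\|_{\X^\beta}+\|\vec y(t)\|_{\HH^{1+\beta}}\le C\K_j^C .
\]
\end{lemma}

\begin{proof}
Call a sequence \emph{tame} if it is bounded by $C\K_j^C$. Since $\K_i\les\jb{j-i}\K_j$ for $i\le j$, tameness is preserved by products and by the sums $\sum_{i\le j}e^{-c(j-i)}$. In this proof, put $Z=\Pi\zeta$, $Y=\Pi y$, and $U=Z+Y$.

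\smallskip\noindent{\it Step 1: energy.} We combine the estimate of \cite{BT} with an integration by parts in time, as in \cite{OP}. Let
\[
E=\tfrac14\|\dt y\|_{L^2}^2+\tfrac14\|\dt y+\g y\|_{L^2}^2+\tfrac12\|y\|_{H^1}^2+\tfrac14\int Y^4 .
\]
The equation gives
\[
\dt E=-\frac\g2\Big(\|\dt y\|_{L^2}^2+\|y\|_{H^1}^2+\int Y^4\Big)-\int\big(f(U)-Y^3\big)\Big(\dt Y+\frac\g2Y\Big).
\]
By H\"older's inequality, on $I_j$ we obtain
\[
\dt E\le-2cE-3\int ZY^2\dt Y+CK_j^3(1+E)^{3/4}
\]
for some $c>0$. Choose $M$ with $M^\alpha\sim CK_j$ so large that $3|\int(P_{>M}Z)Y^2\dt Y|\le cE$. Given a small $\eta>0$, put
\[
\wt E=E+\int(P_{\le M}Z)Y^3+C_\eta K_j^4,
\]
where $C_\eta$ is chosen so that $(1-\eta)E+1\le\wt E\le(1+\eta)E+C_\eta'K_j^4$. Since $\|P_{\le M}\dt Z\|_{L^\infty}\les M\|\dt\zeta\|_{\C^{\alpha-1}}$, we get
\[
\dt\wt E^{1/4}\le-\tfrac c8\wt E^{1/4}+CK_j^C\big(1+\|\dt\zeta\|_{\C^{\alpha-1}}\big).
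\]
For small $\eta$, this yields $E(j+1)^{1/4}\le\theta E(j)^{1/4}+CK_j^C$ with $\theta<1$. It also yields $\sup_{I_j}E\les E(j)+K_j^C$. By iteration, $\sup_{I_j}E$ is tame. Hence so is $\|U\|_{L^6_j}$.

\smallskip\noindent{\it Step 2: integrability.} Suppose that $\|U\|_{L^p_j}$ is tame for some $p\ge6$. Lemma \ref{LEM:lin}(iii) with $q=p/3$ and $r=5p/4$ shows that $\|U\|_{L^{5p/4}_j}$ is tame. So $\|U\|_{L^p_j}$ is tame for all $p<\infty$.

\smallskip\noindent{\it Step 3: regularity.} Call $(\theta,p)$ good if $\sup_LL^\theta\|P_LU\|_{L^p_j}$ is tame. All pairs $(0,p)$ are good. Let $(\theta,p)$ be good and $2\le q<p$. For $L\ge16$ we have $P_Lf(U)=P_L(f(U)-f(P_{\le L/16}U))$. By Step 2 and H\"older's inequality,
\begin{equation}\label{fU}
\sup_LL^\theta\|P_Lf(U)\|_{L^q_j}\quad\text{is tame}.
\end{equation}
Lemma \ref{LEM:lin}(iii) with $r=q$ then shows that $(\min(\alpha,\theta+2/q),q)$ is good.

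Start from $(0,2p)$ and let the exponents decrease inside $[p,2p]$. Each step gains at least $1/p$, so $(\alpha,p)$ is good for every $p<\infty$. By \eqref{fU} and Bernstein's inequality, $\|f(U)\|_{L^1(I_j;\C^{\beta'})}$ is tame for all $\beta'<\alpha$. Inserting this in \eqref{duh} proves the lemma.
\end{proof}

Solutions are therefore global. They depend continuously on the data in $\X$. They converge to solutions of \eqref{SNLW}, locally uniformly in time, when $n\to\infty$ and the data converge. These facts remain true with an additional forcing in $L^2_{\rm loc}H^s$, which only changes $\zeta$. By \eqref{zbound}, all moments of $\K_j$ are bounded uniformly in $j$, for deterministic data as well as for data with law $\muu$.

Let $n<\infty$. The modes $|k|\le2n$ solve a finite-dimensional SDE, and the others solve the linear equation independently of them. Start \eqref{trunc} from $\muu$. By Lemma \ref{LEM:growth}, the time averages of the law converge, along a sequence of times, to an invariant measure $\nuu_n$ with finite moments in $\X$. We fix one such $\nuu_n$. It is the product of a finite-dimensional measure and the Gaussian measure on the remaining modes.

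\section{Proof of Theorem \ref{THM}}\label{SEC:proof}

\subsection{Strategy of the proof}

If $\rho_t$ is the law of a solution, then formally
\[
\frac d{dt}\Ent(\rho_t)\le-2\g\Ent_v(\rho_t)-\E\jb{f(u),v}_{H^s}.
\]
The quantity $-\jb{f(u),v}_{H^s}$ is the derivative of $\frac12\|\vec u\|_{\HH^{s+1}}^2$ along the Hamiltonian flow. It is the one that has to be renormalized in \cite{OTz,GOTW}. In a steady state, its expectation bounds $\Ent_v$. We will show that $\Ent\les1+\Ent_v$, and that the expectation is $O((1+\Ent)^{1/2})$. Together these bounds give $\nuu\ll\muu$.

For the converse, we translate the solution by a trigonometric polynomial in a very short time. The Girsanov cost of doing so diverges, but the entropy stays bounded. This shows that the set where the density of $\nuu$ is positive is translation invariant, and a zero-one law applies.

\subsection{Statements of key results}\label{SUB:key}

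Fix a pair $\vec h=(h^0,h^1)$ of trigonometric polynomials. Fix also a smooth function $\kappa$ with $\kappa=0$ on $(-\infty,0]$ and $\kappa=1$ on $[1,\infty)$. For $0<\vartheta\le1$, put
\[
\phi(t)=\kappa(t/\vartheta)\big(h^0+(t-\vartheta)h^1\big),\qquad \vec\phi=(\phi,\dt\phi),\qquad\lambda(t)=1+\|\dt\phi(t)\|_{L^2}.
\]
Then $\vec\phi(\vartheta)=\vec h$. Moreover, $\sup_{t\le1}\|\phi(t)\|_{L^2}+\int_0^1\lambda\,dt\les1$ uniformly in $\vartheta$. From now on, constants may depend on $\vec h$, but not on $\vartheta$.

Take $n<\infty$ so large that $\Pi\vec h=\vec h$. Let $u$ solve
\begin{equation}\label{control}
\dt^2u+\g\dt u+Au+\Pi f(\Pi u)=\sqrt{2\g}\,A^{-s/2}\xi+(\dt^2+\g\dt+A)\phi
\end{equation}
on $(-\infty,1]$, and let it be a stationary solution with law $\nuu_n$ for $t\le0$. When $\vec h=0$, it is stationary throughout.

By the Borel--Cantelli lemma, $\|\vec u(t)-\vec z(t)\|_\X$ grows at most polynomially as $t\to-\infty$. Hence $u=z+\phi+y$, where $y$ solves \eqref{duh} with $t_0=-\infty$ and $\zeta=z+\phi$. As $y$ has only finitely many modes, Lemma \ref{LEM:growth} applies. For all $\beta<\s$ and $p<\infty$, it gives
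\begin{equation}\label{ybound}
\sup_{t\le1}\E\big(\|\vec y(t)\|_{\X^\beta}+\|\vec y(t)\|_{\HH^{1+\beta}}\big)^p\les1 .
\end{equation}
We set
\[
U=\Pi u,\qquad Q(t)=\jb{f(U),\dt U}_{H^s},\qquad H(t)=\Ent\big(\Law(\vec u(t)-\vec\phi(t))\big).
\]

\begin{proposition}[Entropy inequalities]\label{PROP:ent}
We have
\begin{equation}\label{ent1}
\Ent(\nuu_n)\le-\frac5{2\g}\,\E Q(0)+\E\|f(U(0))\|_{H^{s-1}}^2<\infty,
\end{equation}
and, for $0\le t_1\le1$,
\begin{equation}\label{ent2}
H(t_1)\le H(0)-\int_0^{t_1}\E Q\,dt+\int_0^{t_1}\E\jb{f(U),\dt\phi}_{H^s}dt .
\end{equation}
\end{proposition}

\begin{proposition}[Renormalized energy estimate]\label{PROP:energy}
For $0\le t_1\le1$,
\[
\Big|\int_0^{t_1}\E Q\,dt\Big|\les\Big(1+\sup_{0\le t\le1}H(t)\Big)^{1/2}.
\]
\end{proposition}

\subsection{Proof of Theorem \ref{THM}}

\noindent{\it Step 1: an invariant measure of finite entropy.}
Take $\vec h=0$. Since $d\le3$, we can choose $\beta$ with $\max(0,s-1)<\beta<\s$. The space $\C^\beta$ is an algebra contained in $H^{s-1}$. So the last term in \eqref{ent1} is bounded, by \eqref{zbound} and \eqref{ybound}. Stationarity and Proposition \ref{PROP:energy} give
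\[
\Ent(\nuu_n)\les\big(1+\Ent(\nuu_n)\big)^{1/2}.
\]
The left-hand side is finite, so $\sup_n\Ent(\nuu_n)<\infty$.

By \eqref{zbound} and \eqref{ybound}, the measures $\nuu_n$ are tight on $\X$. Let $\nuu$ be a weak limit of a subsequence. It is invariant for \eqref{SNLW}, by the convergence of the truncated dynamics. Lower semicontinuity gives $\Ent(\nuu)<\infty$, and in particular $\nuu\ll\muu$.

\smallskip\noindent{\it Step 2: the reverse absolute continuity.}
Let $\vec h$ be arbitrary. The last term in \eqref{ent2} is $O(1)$, since $\phi$ has finitely many modes and $\int_0^1\lambda\,dt\les1$. For fixed $n$, \eqref{ent2} shows that $\sup_{[0,1]}H$ is finite. Proposition \ref{PROP:energy} and Step 1 then give $\sup_{[0,1]}H\les1$.

Now let $u$ solve \eqref{control} with $n=\infty$ and initial law $\nuu$. Let $\rho_\vartheta$ be the law of $\vec u(\vartheta)-\vec h$. Passing to the limit in $n$, we get $\Ent(\rho_\vartheta)\les1$ uniformly in $\vartheta$. The function $u-\phi$ solves \eqref{SNLW} with $f$ replaced by $f(\cdot+\phi)$, and $\phi$ is bounded. By the local theory, $\rho_\vartheta\to\nuu$ weakly as $\vartheta\to0$.

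Let $B=\{d\nuu/d\muu>0\}$. For fixed $\vartheta$, the last term in \eqref{control} is a Cameron--Martin shift of the noise. Hence the law of $\vec u(\vartheta)$ is equivalent to $\nuu$, and $\rho_\vartheta(B-\vec h)=1$. By (E3), $\nuu(B-\vec h)=1$. This means that $B\subset B-\vec h$ up to a $\muu$-null set.

The same holds for $-\vec h$, and translation by $\vec h$ preserves $\muu$-null sets. So $B$ is invariant, up to null sets, under all translations by trigonometric polynomials. The Gaussian zero-one law \cite[Section 2.5]{Bog} gives $\muu(B)\in\{0,1\}$. Since $\nuu(B)=1$, we conclude that $\muu(B)=1$, that is, $\muu\ll\nuu$.

\smallskip\noindent{\it Step 3: uniqueness.}
Let $\nuu^{\,1},\nuu^{\,2}$ be ergodic invariant measures, and let $\varphi$ be a bounded Lipschitz function on $\HH^0$. By Birkhoff's theorem, there are $\vec u_1,\vec u_2\in\X$ such that the time averages of $\varphi$ along the solution from $\vec u_i$ tend to $\int\varphi\,d\nuu^{\,i}$ almost surely.

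Let $u$ be the solution from $\vec u_1$. By Lemma \ref{LEM:growth} and Chebyshev's inequality, there is $B_0$ such that the event
\[
\Omega_0=\{\|u\|_{L^6_j}\le B_0\jb j\text{ for all }j\ge0\}
\]
has positive probability. Let $\delta$ be the exponent in Lemma \ref{LEM:lin}(iii) for $(q,r)=(2,6)$. Choose $M_j$ with $M_j^\delta\sim B_1\jb j^2$, where $B_1$ is large.

Let $\wt u$ start from $\vec u_2$ and solve \eqref{SNLW0} with the same noise and the additional forcing
\[
F=P_{\le M_j}\big(f(\wt u)-f(u)\big)\quad\text{on }I_j .
\]
We switch $F$ off at the first time $\tau$ at which $\int_0^\tau\|F\|_{H^s}^2dt$ reaches a level $R$, to be chosen. Then $\wt u$ is global. By Girsanov's theorem, its law on the whole half-line is equivalent to the law of the solution from $\vec u_2$.

Up to time $\tau$, the difference $w=\wt u-u$ solves
\[
(\dt^2+\g\dt+A)w=-P_{>M_j}\big(f(u+w)-f(u)\big)\quad\text{on }I_j .
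\]
Put $a_j=\|\mathbf 1_{t<\tau}w\|_{L^6_j}$. On $\Omega_0$, Lemma \ref{LEM:lin}(iii) gives
\[
a_j\le C_0e^{-\g j/8}+C\sum_{i=0}^je^{-\g(j-i)/3}M_i^{-\delta}\big(1+B_0\jb i+a_i\big)^2a_i ,
\]
where $C_0$ depends only on $\vec u_1$ and $\vec u_2$. If $B_1$ is large, a continuity argument yields $a_j\le2C_0e^{-\g j/8}$ for all $j$. Therefore
\[
\int_0^\tau\|F\|_{H^s}^2dt\les\sum_jM_j^{2s}\jb j^4e^{-\g j/4}<\infty,
\]
with a bound independent of $R$. For large $R$, we thus have $\tau=\infty$ on $\Omega_0$, and $\vec w(t)\to0$ in $\HH^0$ there. Comparing the time averages on $\Omega_0$ gives $\int\varphi\,d\nuu^{\,1}=\int\varphi\,d\nuu^{\,2}$. Hence $\nuu^{\,1}=\nuu^{\,2}$, and uniqueness follows from the ergodic decomposition. \qed

\begin{proof}[Proof of Corollary \ref{COR}]
Let $p=d\muu/d\nuu$ and $R>0$. We have $\muu\le R\nuu+\mathbf 1_{p>R}\,\muu$ and $\nuu\le R\muu+\mathbf 1_{p<1/R}\,\nuu$. Applying the Markov semigroup and using the invariance of $\nuu$, we get
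\[
\muu^{\,t}(B)\le R\nuu(B)+\muu(p>R),\qquad\nuu(B)\le R\muu^{\,t}(B)+\nuu(p<1/R).
\]
The last term in each inequality tends to $0$ as $R\to\infty$. Since $\nuu$ and $\muu$ are equivalent, both implications follow. The convergence of the averages is the mean ergodic theorem for the evolution of densities in $L^1(\nuu)$. By uniqueness, the only fixed points of this evolution are constants.
\end{proof}

\section{Entropy inequalities}\label{SEC:ent}

In this section we prove Proposition \ref{PROP:ent}. The modes $|k|>2n$ do not contribute to the entropies, and we discard them. Let $(x,w)$ be the coordinates of $A^{s/2}(\vec u-\vec\phi)$ in a real $L^2$-orthonormal basis of the remaining modes. Then
\begin{equation}\label{SDE}
dx=w\,dt,\qquad dw=-\big(Ax+\g w+F(t,x)\big)dt+\sqrt{2\g}\,d\mathcal B ,
\end{equation}
where $\mathcal B$ is a standard Brownian motion, $A\ge1$ is a symmetric matrix, and $F=A^{s/2}\Pi f(U)$. The Gaussian reference measure is $N(0,A^{-1})\otimes N(0,I)$. In these variables,
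\begin{equation}\label{dict}
\jb{F,w}=Q-\jb{f(U),\dt\phi}_{H^s},\qquad|A^{-1/2}F|\le\|f(U)\|_{H^{s-1}}.
\end{equation}

\subsection{Entropy balance}

\begin{lemma}\label{LEM:bal}
Let $F$ be smooth with $|F|\les1+|x|^3$. Let $(x,w)$ solve \eqref{SDE}, and suppose that $\sup_{t\le T}(|x|+|w|)$ has finite moments. If its law $\rho_t$ satisfies $\Ent(\rho_0)<\infty$, then
\[
\Ent(\rho_T)+2\g\int_0^T\Ent_v(\rho_t)\,dt\le\Ent(\rho_0)-\int_0^T\E\jb{F,w}\,dt .
\]
\end{lemma}

\begin{proof}
Assume first that $F$ has compact support in $x$. With time step $\eta$, alternate between the flow of $\dot x=w$, $\dot w=-Ax-F$ and the Ornstein--Uhlenbeck evolution $dw=-\g w\,dt+\sqrt{2\g}\,d\mathcal B$.

The first flow preserves Lebesgue measure. It therefore changes $\Ent$ by the increment of $\frac12\E(\jb{Ax,x}+|w|^2)$, which is $-\int\E\jb{F,w}\,dt$.

The second evolution does not change $x$. By the Gaussian logarithmic Sobolev inequality, it multiplies $\Ent_v$ by at most $e^{-2\g\eta}$. By \eqref{chain}, it lowers $\Ent$ by at least $2\g\eta$ times the new value of $\Ent_v$.

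Sum over the steps and let $\eta\to0$. The scheme converges in mean square, so lower semicontinuity and Fatou's lemma give the claim.

In general, replace $F$ by $\chi(x/R)F$. This changes the solution only on an event of probability $O(R^{-p})$, for every $p$. The moments of the modified solution grow at most polynomially in $R$. So the right-hand side converges as $R\to\infty$, and lower semicontinuity applies again.
\end{proof}

\subsection{From the velocity to the position}

\begin{lemma}\label{LEM:hypo}
Let $F=F(x)$ be smooth and of polynomial growth. Let $\rho$ be an invariant probability measure of \eqref{SDE} with finite moments and with a Lebesgue density. Then
\[
\Ent(\rho)\le5\Ent_v(\rho)+\int|A^{-1/2}F|^2d\rho .
\]
\end{lemma}

\begin{proof}
We may assume that $\Ent_v(\rho)<\infty$. Let $(x,w)\sim\rho$. Let $q$ be the density of $x$, and let $g$ be the density of $N(0,A^{-1})$.

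By the theorems of Brenier and McCann \cite{McC}, there is a convex function $\varphi$ whose gradient $\mathcal T$ maps $q$ to $g$. Its Alexandrov Hessian $\mathcal M$ satisfies $q=(g\circ\mathcal T)\det\mathcal M$ almost surely. With $\Phi=x-\mathcal T(x)$, this reads
\begin{equation}\label{MA}
\log\frac qg=\log\det\mathcal M+\jb{Ax,\Phi}-\frac12\jb{A\Phi,\Phi}.
\end{equation}

Let $\Psi$ be a smooth vector field with bounded derivatives. Testing invariance against $\jb{\Psi(x),w}$ gives
\begin{equation}\label{virial}
\E\jb{D\Psi(x)w,w}=\E\jb{\Psi(x),Ax+\g w+F}.
\end{equation}
We apply this to a mollification of $\nabla\varphi_R$, where $\varphi_R(x)=\inf_{x'}\{\varphi(x')+R|x-x'|\}$ and $R$ is large. This function is convex and $R$-Lipschitz. It agrees with $\varphi$ near almost every point at which $|\mathcal T|<R$. In particular, $|\nabla\varphi_R|\le|\mathcal T|$ almost surely.

The mollified Hessians are nonnegative and converge almost everywhere to the Alexandrov Hessian of $\varphi_R$. Remove the mollification and then let $R\to\infty$. We use Fatou's lemma on the left of \eqref{virial}, and dominated convergence on the right, recalling that $\mathcal T(x)$ is Gaussian. This gives
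\[
\E\jb{\mathcal Mw,w}\le\E\jb{\mathcal T,Ax+\g w+F}.
\]
Subtracting this from \eqref{virial} with $\Psi(x)=x$, we obtain
\begin{equation}\label{virial2}
\E\jb{\Phi,Ax+\g w+F}\le\E\jb{(I-\mathcal M)w,w}.
\end{equation}

Let $\mathfrak h(x)$ be the entropy of the conditional law of $w$ given $x$, relative to $N(0,I)$. Then $\E\mathfrak h=\Ent_v(\rho)$. Let $\bar w=\E[w|x]$. Apply (E1) conditionally on $x$, first to $\frac12\jb{(I-\mathcal M)w,w}$ and then to $\jb{\bar w,w}$. We get
\begin{equation}\label{DV}
\log\det\mathcal M+\E\big[\jb{(I-\mathcal M)w,w}\,\big|\,x\big]\le2\mathfrak h,\qquad|\bar w|^2\le2\mathfrak h .
\end{equation}
In particular, the right-hand side of \eqref{MA} is bounded above by an integrable function. Combining \eqref{MA}, \eqref{virial2}, and \eqref{DV},
\begin{align*}
\Ent(q|g)&\le2\Ent_v(\rho)-\E\jb{\Phi,\g\bar w+F}-\tfrac12\E\jb{A\Phi,\Phi}\\
&\le2\Ent_v(\rho)+\tfrac12\E\big|A^{-1/2}(\g\bar w+F)\big|^2\\
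&\le4\Ent_v(\rho)+\E|A^{-1/2}F|^2 .
\end{align*}
The lemma follows from \eqref{chain}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:ent}]
Apply Lemma \ref{LEM:bal} with $\phi=0$ and Gaussian initial law, so that $\Ent(\rho_0)=0$. Divide by $T$, and let $T\to\infty$ along the sequence defining $\nuu_n$. Convexity, lower semicontinuity, and the uniform moment bounds give
\[
2\g\Ent_v(\nuu_n)\le-\E Q(0)<\infty .
\]
The finite-dimensional factor of $\nuu_n$ has a density, by H\"ormander's theorem. Lemma \ref{LEM:hypo} and \eqref{dict} now give \eqref{ent1}. Inequality \eqref{ent2} is Lemma \ref{LEM:bal} with initial law $\nuu_n$.
\end{proof}

\section{Renormalized energy estimate}\label{SEC:energy}

We now prove Proposition \ref{PROP:energy} in the setting of Subsection \ref{SUB:key}. Write $U=Z+Y$ with $Z=\Pi z$ and $Y=\Pi y+\phi$, and put $V=\dt U$. Thus
\begin{equation}\label{Yduh}
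Y(t)=\phi(t)-\Pi^2\int_0^\infty\D(r)f(U(t-r))\,dr .
\end{equation}
The symbol $\lea$ denotes a bound which holds for every $\eps>0$, up to a factor $C_\eps$ times the $\eps$-th power of the largest frequency parameter present.

\subsection{Renormalization and dyadic decomposition}

Define
\[
R=\frac12\int U^3A^sU,\qquad\wt Q=\frac12\int\big(U^3A^sV-3U^2VA^sU\big),
\]
so that $\jb{U^3,V}_{H^s}=\dt R+\wt Q$. Let $c=\E Z^2$ and $c'=\E[ZA^sZ]$. The constant $c$ is bounded, while $c'$ diverges with $n$. Since $Z$ and $\dt Z$ are independent at equal times,
\[
\wick{\wt Q}=\wt Q+3c'\int UV,\qquad
\wick R=R-\frac32c\|U\|_{H^s}^2-\frac32c'\int U^2+\frac32cc'.
\]
As in \cite{OTz,GOTW}, the divergent terms cancel, and we obtain
\begin{equation}\label{renorm}
Q=\wick{\wt Q}+\dt\Big(\wick R+\frac{3c+m-1}2\big(\|U\|_{H^s}^2-\E\|Z\|_{H^s}^2\big)\Big).
\end{equation}

A \emph{block} of frequency $N_j$ is a field
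\[
u_j(t,x)=N_j^{\s-\ell}P_{N_j}\dt^\ell U(t,x+x_j),\qquad\ell\in\{0,1\},\quad x_j\in\T^d .
\]
Replacing $U$ by $Z$ or $Y$ defines $z_j$ and $y_j$. The fields $z_j$ satisfy the hypothesis of Lemma \ref{LEM:wick}. By \eqref{zbound} and \eqref{ybound}, for $t\le1$ and $p<\infty$,
\begin{equation}\label{blocks}
\|z_j\|_{L^p(\Omega;L^\infty)}+\|y_j\|_{L^p(\Omega;L^\infty)}\lea1,\qquad\|y_j\|_{L^p(\Omega;L^2)}\lea N_j^{-1}.
\end{equation}
If $\ell=1$, the bounds on $y_j$ carry an additional factor $\lambda(t)$.

Consider four blocks, at most one of which has $\ell=1$. Order them so that $N=N_1\ge N_2\ge N_3\ge N_4$, and put
\[
T(t)=\E\int\wick{u_1u_2u_3u_4}dx .
\]
This vanishes unless $N_2\sim N$. The next two lemmas hold uniformly in the translations $x_j$.

\begin{lemma}\label{LEM:T1}
For $0\le t\le1$, we have $|T(t)|\lea\lambda(t)N^{-d/2}(1+H(t))^{1/2}$. The factor $\lambda(t)$ is absent if all blocks have $\ell=0$.
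\end{lemma}

\begin{lemma}\label{LEM:T2}
Let $d=3$, and let $N_3$ be so large that $P_L\vec h=0$ for $L\ge N_3$. Then, for $0\le t_1\le1$,
\[
\Big|\int_0^{t_1}T(t)\,dt\Big|\lea N^{-1}N_3^{-1}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{PROP:energy}]
Integrate \eqref{renorm} in time and take expectations. We first bound the boundary terms. Take the coupling (E2) of $\vec u(t)-\vec\phi(t)$ with $\vec z\,'\sim\muu$, and put $Z'=\Pi z'$. Then
\[
\big|\E\|U\|_{H^s}^2-\E\|Z'\|_{H^s}^2\big|\le\E\big[\|U+Z'\|_{H^{s-1}}\|U-Z'\|_{H^{s+1}}\big]\les(1+H(t))^{1/2}.
\]

Next, decompose the four factors in $R$ dyadically, and write $A^s$ as a convolution on each piece. Each piece of $\E\wick R$ becomes a superposition of quantities $T(t)$, with total weight $\les N^{2s-2\s}=N^{d-2}$. Since $d\le3$, Lemma \ref{LEM:T1} gives a convergent sum, and $|\E\wick R|\les(1+H(t))^{1/2}$.

It remains to bound $\wick{\wt Q}$. Let $k_1+\dots+k_4=0$ be the frequencies of its four factors, with $|k_i|\sim N_i$, and let $V$ be the $j$-th factor. The symbol is
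\[
\frac12\Big(\jb{k_j}^{2s}-\sum_{i\ne j}\jb{k_i}^{2s}\Big).
\]
We claim that each dyadic piece is a superposition of quantities $T(t)$ with total weight
\begin{equation}\label{weight}
\les\big(N^{2s}N_3+NN_3^{2s}\big)\big(N^2N_3N_4\big)^{-\s}.
\end{equation}
If $N_j\les N_3$, this follows by treating the four terms of the symbol separately. Otherwise $j\in\{1,2\}$ and $N_3\ll N$. The terms $\jb{k_3}^{2s}$ and $\jb{k_4}^{2s}$ then account for $NN_3^{2s}$. The remaining difference $\jb{k_1}^{2s}-\jb{k_1+k_3+k_4}^{2s}$ equals $N^{2s-1}N_3$ times a function of $(k_1/N,k_3/N_3,k_4/N_3)$ with bounded derivatives on the relevant region. Cutting it off and writing it as a Fourier integral proves the claim.

If $d=2$, then $\s=s$ and \eqref{weight} is $\les N^{1-\min(s,1)}$. Lemma \ref{LEM:T1} gives a convergent sum.

If $d=3$, then $2s>1$ and \eqref{weight} is $\les NN_3^{1-\s}$. When $N_3\le N^{1/4}$, or when $N$ is bounded, Lemma \ref{LEM:T1} bounds the time integral of the piece by
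\[
N^{-1/4+\eps}\big(1+\sup H\big)^{1/2}.
\]
In the other cases, Lemma \ref{LEM:T2} bounds it by $N^\eps N_3^{-\s}\le N^{\eps-\s/4}$. Both bounds are summable over the dyadic parameters when $\eps$ is small.
\end{proof}

\subsection{The entropic bound}

The next argument splits the solution into a Gaussian field and a Cameron--Martin remainder. The same splitting underlies the variational method of \cite{BG} used in \cite{GOTW}. Here it is supplied by Talagrand's inequality.

\begin{proof}[Proof of Lemma \ref{LEM:T1}]
The quantity $T(t)$ depends only on the law of $\vec u(t)$. Use the coupling (E2) as above, and write $u_j=z_j'+h_j$, where $z_j'$ is the block built from $\vec z\,'$. Up to the factor $\lambda(t)$ for a block with $\ell=1$,
\[
\|h_j\|_{L^2(\Omega;L^2)}\les N_j^{-d/2}(1+H(t))^{1/2},\qquad\|h_j\|_{L^p(\Omega;L^\infty)}\lea1 .
\]
The second bound holds because it holds for both $u_j$ and $z_j'$.

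Expand by \eqref{binom}. The term without any $h_j$ has mean zero. In each other term, let $M$ be the largest frequency among the factors $h_j$. Place that factor in $L^2$ and the other factors $h_j$ in $L^\infty$. If $1\notin J$, then $M=N$ and the claim follows. If $1\in J$, only the frequencies $\les M$ of $\wick{z'_J}$ contribute. Lemma \ref{LEM:wick} gives
\[
\|P_{\le CM}\wick{z_J'}\|_{L^p(\Omega;L^2)}\les(M/N)^{d/2}.
\]
Multiplying by $M^{-d/2}$ and using H\"older's inequality on $\Omega$ proves the lemma.
\end{proof}

\subsection{The dispersive bound}

\begin{proof}[Proof of Lemma \ref{LEM:T2}]
Consider the covariance $C(r,x)=\E[z_i(t,x)z_{i'}(t-r,0)]$ of two Gaussian blocks. It vanishes unless $N_{i'}\sim N_i$. Up to a translation, its Fourier coefficients have the form
\[
N_i^{-3}e^{-\g|r|/2}\sum_\pm e^{\pm ir\omega(k)}b_\pm(k/N_i).
\]
By Lemma \ref{LEM:lin}(i),
\begin{equation}\label{cov}
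\|C(r)\|_{L^2}\les N_i^{-3/2},\qquad\|C(r)\|_{L^\infty}\les\jb{N_ir}^{-1}.
\end{equation}

Expand $T=\sum_JT_J$ by \eqref{binom}, using $u_j=z_j+y_j$. The purely Gaussian term vanishes. If two of the indices $1,2,3$ lie outside $J$, place the corresponding $y_j$ in $L^2$. Then \eqref{blocks} gives $|T_J|\lea\lambda(t)N^{-1}N_3^{-1}$, as required.

In the remaining terms, let $j$ be the smallest index outside $J$. We use the equation for $y_j$. The function $\phi$ does not contribute to it. For $j\le3$ this is our assumption on $N_3$, and for $j=4$ it holds because $\phi$ is deterministic and $\E\wick{z_1z_2z_3}=0$. By \eqref{Yduh}, we may therefore substitute
\[
y_j(t)=N_j^{\s-1}\int_0^\infty G(r)f(U(t-r))\,dr ,
\]
where $G(r)$ is a Fourier multiplier supported in $|k|\le2N_j$, with symbol $O(e^{-\g r/2})$.

Decompose $f(U)$ into products of one or three blocks with $\ell=0$, labeled by indices in $\{5,6,7\}$. Each product has a coefficient $O(\prod N_i^{-\s})$, and its largest frequency is $\gtrsim N_j$. These coefficients absorb the factor $N_j^\s$ and make the sum over the new frequencies converge, even with the losses allowed in $\lea$.

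Splitting each new block into its two parts, we are reduced to replacing $y_j(t)$ by
\begin{equation}\label{subs}
N_j^{-1}\int_0^\infty G(r)\big(z_{J'}\Psi\big)(t-r)\,dr .
\end{equation}
Here $z_{J'}$ is an ordinary product of Gaussian blocks, and $\Psi$ is a product of blocks $y_i$. Let $M'$ be the largest frequency in $\Psi$, with $M'=1$ if the product is empty. Then $\Psi$ has frequencies $\les M'$, and $\|\Psi\|_{L^p(\Omega;L^2)}\lea1/M'$.

\smallskip\noindent{\it Case 1: $j\le3$.}
Write $\{1,2,3\}=\{j,a,b\}$ with $a<b$. Then $a,b\in J$, $N_a\sim N$, and $N_jN_b\gtrsim NN_3$. If $4\notin J$, let $\Phi=y_4$ and $M=N_4$. Otherwise let $\Phi=1$ and $M=1$. It suffices to show that
\begin{equation}\label{case1}
\Big|\E\int\big(\wick{z_J}\Phi\big)(t)\,G(r)\big(z_{J'}\Psi\big)(t-r)\,dx\Big|\lea\lambda(t)e^{-\g r/2}\Big(\frac1{N_b}+\frac1{\jb{N_br}}\Big).
\end{equation}
Indeed, integration in $r$ then gives $1/N_b$ up to a logarithm. We omit the factor $\lambda(t)e^{-\g r/2}$ below.

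If $MM'\ge N_b$, place $\Phi$ and $\Psi$ in $L^2$ and the Gaussian factors in $L^\infty$. This gives $(MM')^{-1}\le1/N_b$.

Suppose now that $MM'<N_b$. By Wick's theorem, the product of $\wick{z_J}$ and $z_{J'}$ is a sum of Wick products indexed by contractions, and no contraction joins two indices of $J$.

Consider first a term in which $a$ or $b$ is not contracted. In Fourier variables it equals
\[
\sum_{|k|\les M,\ |k'|\les M'}\ft\Phi(k)\ft\Psi(k')X_{k,k'} .
\]
Each $X_{k,k'}$ is a sum as in Lemma \ref{LEM:wick} over the uncontracted blocks. Its coefficient is bounded, because the Fourier coefficients of each covariance have bounded $\ell^1$ norm. Hence $\|X_{k,k'}\|_{L^2(\Omega)}\les N_b^{-3/2}$. By the Cauchy--Schwarz inequality, this term contributes
\[
\lea(MM')^{-1}(MM')^{3/2}N_b^{-3/2}\le1/N_b .
\]

Consider next a term in which both $a$ and $b$ are contracted, necessarily with indices in $J'$. Denote the two covariances by $C_a$ and $C_b$, and the kernel of $G(r)$ again by $G$. This term equals
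\[
\iint(GC_aC_b)(x-x')\,\Xi(x,x')\,dx\,dx',
\]
where $\Xi$ collects the other factors and satisfies $\E|\Xi(x,x')|\lea1$. By \eqref{cov},
\[
\|GC_aC_b\|_{L^1}\le\|G\|_{L^2}\|C_a\|_{L^2}\|C_b\|_{L^\infty}\les N_j^{3/2}N^{-3/2}\jb{N_br}^{-1}\les\jb{N_br}^{-1}.
\]
This proves \eqref{case1}.

\smallskip\noindent{\it Case 2: $j=4$.}
Let $\Gamma=\wick{z_1z_2z_3}$. We insert \eqref{subs}, set $t'=t-r$, and integrate in $t$ first. With $G^\top$ the transposed multiplier, put
\[
\Theta(t')=\int_{\max(0,t')}^{t_1}G(t-t')^\top\Gamma(t)\,dt .
\]
It suffices to show that, for all $t'\le t_1$,
\begin{equation}\label{case2}
\Big|\E\int\big(\Theta\,z_{J'}\Psi\big)(t')\,dx\Big|\lea e^{-\g|t'|/2}\,\frac{N_4}{NN_3}.
\end{equation}
Again we omit the exponential factor, which comes from $G$.

The covariance of $\Gamma(t)$ and $\Gamma(\tilde t)$ is a sum of products of three covariances, one for each of $z_1,z_2,z_3$. By \eqref{cov}, its $L^1$ norm is $\les N^{-3}\jb{N_3(t-\tilde t)}^{-1}$. Integrating in $t$ and $\tilde t$, we get
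\begin{equation}\label{Theta}
\|\ft\Theta(l)\|_{L^2(\Omega)}\lea N^{-3/2}N_3^{-1/2}\mathbf 1_{|l|\le2N_4}\le\frac1{NN_3}\mathbf 1_{|l|\le2N_4}.
\end{equation}
Thus $\|\Theta\|_{L^2(\Omega;L^2)}\lea N_4^{3/2}/(NN_3)$. If $M'\ge N_4^{1/2}$, we obtain \eqref{case2} by placing $\Psi$ in $L^2$.

Suppose that $M'<N_4^{1/2}$. Expand $\Theta z_{J'}$ by Wick's theorem, and let $X$ be a term with exactly $e$ contractions between $\Gamma$ and $z_{J'}$.

If $e=3$, then $\Psi=1$ and $X$ is deterministic. It is the time integral of $G$ paired with a product of three covariances. Since $\|G\|_{L^\infty}\les N_4^3$, \eqref{cov} gives
\[
|X|\les N_4^3N^{-3}\int_0^1\jb{N_3(t-t')}^{-1}dt\lea\frac{N_4}{NN_3}.
\]

If $e\le2$, the Cauchy--Schwarz inequality over the frequencies $|k|\les M'$ of $\Psi$ gives
\[
\Big|\E\int X\Psi\,dx\Big|\lea(M')^{1/2}\sup_k\|\ft X(k)\|_{L^2(\Omega)} .
\]
Since $M'\le N_4$, it remains to prove that
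\begin{equation}\label{last}
\|\ft X(k)\|_{L^2(\Omega)}\lea\frac{N_4^{1/2}}{NN_3}.
\end{equation}

For $e=0$, $X$ is the Wick product of $\Theta$ with a homogeneous chaos component of $z_{J'}$. This component is bounded in $L^2(\Omega;L^2)$, and the coefficients $\ft\Theta(l)$ are orthogonal. So \eqref{last} follows from \eqref{orth} and \eqref{Theta}.

For $e=1,2$, we work at fixed $t$ and apply Lemma \ref{LEM:wick} to the uncontracted blocks. The multiplier $G$ imposes $|k_1+k_2+k_3|\le2N_4$. When the other frequencies are fixed, this confines one contracted frequency to a ball of radius $2N_4$, which makes the coefficient small.

If $e=1$, the coefficient is $O((N_4/N_3)^3)$, and one of $z_1,z_2$ is uncontracted. The resulting bound is
\[
(N_4/N_3)^3N^{-3/2}\le\frac{N_4}{N_3N^{3/2}}\le\frac{N_4^{1/2}}{NN_3}.
\]
If $e=2$, one of $z_1,z_2$ is contracted, so the coefficient is $O((N_4/N)^3)$. The uncontracted block of $\Gamma$ has frequency at least $N_3$. The resulting bound is
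\[
(N_4/N)^3N_3^{-3/2}\le\frac{N_4}{NN_3^{3/2}}\le\frac{N_4^{1/2}}{NN_3}.
\]
This proves \eqref{last}, and with it the lemma.
\end{proof}

\end{document}
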